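\documentclass[10pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,textwidth=6.8in,textheight=9in,centering]{geometry}
\usepackage[parfill]{parskip}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\K}{\mathcal K}
\newcommand{\En}{\mathcal E}
\newcommand{\one}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\F}{\mathrm F}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\numberwithin{equation}{section}

\title{The Optimal Bound for Higher Rank Kadison--Singer}
\author{Claude}
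\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider positive semidefinite matrices of rank at most $r$ and norm at most $\varepsilon\le1$ that sum to the identity. We prove that their worst-case discrepancy is $\min\{1,\sqrt{\varepsilon\log(2+r\varepsilon)}\}$, up to absolute constants, for all $r$ and $\varepsilon$. This sharpens Kathuria's bound $O(\sqrt{\varepsilon\log(2r)})$.

The upper bound needs neither positivity nor a rank hypothesis. Any Hermitian matrices with $\norm{\sum_iA_i^2}\le\sigma^2$ and $\norm{A_i}_\F\le\kappa$ have a signing of norm $O(\sigma\sqrt{\log(2+\kappa^2/\sigma^2)})$. This is optimal for all $\sigma$ and $\kappa$, and it replaces the linear dependence on $\kappa$ in a theorem of Akbas and Sra by the square root of a logarithm. The proof estimates a weighted Dirichlet eigenvalue of the discrepancy body, using a sharp Gaussian small-ball inequality and a decomposition of the inputs into spectral scales. It establishes existence and does not give an efficient algorithm.

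Applications include multiway partitions and spanning trees that are spectrally thin for many weightings at once.
\end{abstract}

\section{Introduction}

Marcus, Spielman, and Srivastava solved the Kadison--Singer problem by showing that rank-one positive matrices of norm at most $\varepsilon$ with sum $I$ can be signed with discrepancy $O(\sqrt\varepsilon)$ \cite{Wea,MSS}. For inputs of rank $r$, each still receiving a single sign, Kathuria proved the bound $O(\sqrt{\varepsilon\log(2r)})$ and left the optimal rank dependence open \cite{K3}. A theorem of Akbas and Sra gives $O(\sqrt{\varepsilon(1+r\varepsilon)})$ \cite{AS2}. We determine the correct order throughout the range.

\begin{theorem}[Optimal higher-rank signing]\label{thm:main}
Let $r\ge1$ be an integer and $0<\varepsilon\le1$. If $A_1,\dots,A_N\in\mathbb C^{D\times D}$ are positive semidefinite and
\[
 \sum_iA_i=I,\qquad \norm{A_i}\le\varepsilon,\qquad \rank A_i\le r,
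\]
then some $\chi\in\{-1,1\}^N$ satisfies
\[
 \Bigl\|\sum_i\chi_iA_i\Bigr\|\le\min\bigl\{1,\,10^6\sqrt{\varepsilon\log(2+r\varepsilon)}\bigr\}.
\]
Conversely, for every $r$ and $\varepsilon$ there is such a family all of whose signings have norm at least $c\min\{1,\sqrt{\varepsilon\log(2+r\varepsilon)}\}$, where $c>0$ is absolute.
\end{theorem}

The order improves on both earlier bounds when $r\varepsilon\to\infty$ and $r\varepsilon=\varepsilon^{-o(1)}$. For instance, at $r\approx\varepsilon^{-1}\log(1/\varepsilon)$ they give $\sqrt{\varepsilon\log(1/\varepsilon)}$, and the truth is $\sqrt{\varepsilon\log\log(1/\varepsilon)}$. The upper bound is a special case of a theorem about arbitrary Hermitian matrices.

\begin{theorem}[Variance and Frobenius norm]\label{thm:general}
Let $\sigma,\kappa>0$, and let $A_1,\dots,A_N\in\mathbb C^{D\times D}$ be Hermitian with $\norm{\sum_iA_i^2}\le\sigma^2$ and $\norm{A_i}_\F\le\kappa$. Then some $\chi\in\{-1,1\}^N$ satisfies
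\[
 \Bigl\|\sum_i\chi_iA_i\Bigr\|\le10^6\,\sigma\sqrt{\log\bigl(2+\kappa^2/\sigma^2\bigr)}.
\]
For every $\sigma$ and $\kappa$, this is best possible up to the absolute constant.
\end{theorem}

For Theorem~\ref{thm:main}, take $\sigma^2=\varepsilon$ and $\kappa^2=r\varepsilon^2$; the bound $1$ holds for every signing. One may also take $\kappa^2=\varepsilon\max_i\Tr A_i$, which gives $O(\sqrt{\varepsilon\log(2+\max_i\Tr A_i)})$ with no restriction on the rank.

Logarithms are natural unless a base is shown, and no effort has gone into the constants. Kathuria's signs can be computed with polynomial work in a real-arithmetic model. Our argument is not algorithmic, and we do not know whether the optimal bounds can be reached in polynomial time.

\subsection{The barrier and the scales}

By a criterion of Guo, Fang, and Lu \cite{GFL}, it suffices to prove the following. For every probability vector $w$, the operator $-\sum_iw_i\partial_i^2$ has a bounded first Dirichlet eigenvalue on the body $\{x:\norm{\sum_ix_iA_i}<R\}$. Normalize $\sigma=1$. A test function built from the log-determinant barrier pays for every eigenvalue of $\sum_ix_iA_i$, and its energy is governed by $\kappa^2$. We use a barrier that vanishes in the bulk of the spectrum. Only a fraction $e^{-cR^2}$ of the eigenvalues should then contribute, which suggests $R\asymp\sqrt{\log\kappa}$.

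The difficulty is that the energy weighs eigenvectors by the matrix $\sum_iw_iA_i^2$. Gaussian tails bound the number of large eigenvalues, but not their overlap with the heavy directions of this matrix. We therefore enlarge it to a matrix $S$ with
\[
 \Tr S=O(\kappa^2),\qquad \sum_iA_iSA_i\preceq2S,
\]
and cut the spectrum of $S$ into scales whose ratio is a power of $\kappa$.

Between neighboring scales, $S$ is scalar up to a power of $\kappa$, so counting eigenvalues is enough. There we use a small-ball inequality (Theorem~\ref{thm:smallball}) along an Ornstein--Uhlenbeck path. Between distant scales, the inequality for $S$ makes one of the two rectangular variances polynomially small. A Poincar\'e inequality then bounds the overlap directly. Both estimates come from the same barrier measure.

\subsection{Related bounds and sources of the method}

The closest result to Theorem~\ref{thm:general} is the bound $O(\sigma+\kappa)$ of Akbas and Sra \cite{AS2}. They also prove a version with an off-diagonal variance in place of $\sigma$; it contains the Koml\'os theorem and is not implied by our results. At rank one, $\kappa\le\sigma$ and the bound $4\sigma$ is due to Kyng, Luh, and Song \cite{KLS}. Interlacing arguments give $O(\sqrt{r\varepsilon})$ in the setting of Theorem~\ref{thm:main} \cite{Coh,Bra}. Algorithms for Kadison--Singer problems appear in \cite{EJ,K2,JSS,K3}.

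For $N$ Hermitian contractions of rank at most $r$, Theorem~\ref{thm:general} gives $O(\sqrt{N\log(2+r/N)})$ in any dimension. The case $r=D\le N$ is the Matrix Spencer theorem \cite{AS1}, and the case $r=D>N$ is Kathuria's rectangular bound \cite{K1}. For a set system with sets of size at most $L$ and degree at most $k$, diagonal matrices give $O(\sqrt{L\log(2+k/L)})$, compared with $O(\sqrt{L\log(2k)})$ in \cite{K3} and $O(\sqrt k)$ in \cite{GFL}.

Several ideas are taken from earlier work. Truncated logarithmic barriers and resolvent-weighted Poincar\'e inequalities, including the tensor square of the resolvent, were introduced by Akbas and Sra \cite{AS1}. Bansal and Kook simplified that argument \cite{BK} using Cordero-Erausquin's matrix Brascamp--Lieb inequality \cite{CE}. The quadratic term in our barrier plays the role of the projection step of Bansal, Jiang, and Meka \cite{BJM}. Fisher information and Dirichlet eigenvalues enter discrepancy through \cite{SV,GFL,Ban}, and were applied to matrices in \cite{AS2}. What we add is the separation of scales, the estimate for distant scales, and the Gaussian decay in the small-ball inequality. The latter lowers the exponent of the logarithm in \cite[Theorem~1.3]{AS1} from $2$ to $1/2$.

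\paragraph{Organization.}
Section~\ref{sec:energy} reduces signing to an energy bound, and Section~\ref{sec:barrier} constructs the barrier measure. Sections~\ref{sec:smallball} and~\ref{sec:tall} derive the two estimates, which Section~\ref{sec:existence} combines into the upper bounds. The lower bounds and the applications come last.

\section{Energy and signings}\label{sec:energy}

We write $|\cdot|$ for the Euclidean norm, $\norm\cdot$ for the operator norm, and $\gamma$ for the standard Gaussian measure on $\R^N$. For a family of matrices $B_i$, put $B(x)=\sum_ix_iB_i$. A \emph{body} is a nonempty open convex set $\K=-\K$, possibly unbounded.

\subsection{Four known inequalities}

\paragraph{Directional variation \cite[Corollary~2.3]{GFL}.}
Suppose a bounded body $\K$ carries a probability density $\rho\in C_c^1(\K)$ with $\int|\partial_u\rho|\le|u|$ for every $u$. Then any finitely many vectors of length at most $1/3$ have a signed sum in $\K$.

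\paragraph{Gaussian correlation \cite{Roy}.}
For a centered Gaussian vector, the probability of an intersection of symmetric convex sets is at least the product of their probabilities. Monotone convergence extends this to countably many sets, each depending on finitely many values of a centered Gaussian process. Decomposing into level sets gives the following consequence. If $V$ and $\phi\ge0$ are even and convex, where $V$ may take the value $+\infty$, and $\dd\mu\propto e^{-V}\dd\gamma$, then
\begin{equation}\label{eq:domination}
 \E_\mu\phi\le\E_\gamma\phi .
\end{equation}

\paragraph{Gaussian series \cite[Lemmas~3.4 and~4.3]{Tro}.}
For real symmetric $m\times m$ matrices with $\sum_iB_i^2\preceq\nu I$,
\begin{equation}\label{eq:mgf}
 \E_\gamma\Tr e^{\theta B(x)}\le me^{\theta^2\nu/2}\qquad(\theta\in\R).
\end{equation}

\paragraph{Matrix Brascamp--Lieb \cite{CE}.}
We use the form for convex domains given in \cite[Lemma~2.3]{AS1}. Let $\mathsf W$ be a smooth, integrable, positive definite matrix function on an open convex set $\Omega\subseteq\R^N$. Put
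\[
 \Theta_{ij}(\mathsf W)=(\partial_i\mathsf W)\mathsf W^{-1}(\partial_j\mathsf W)-\partial_{ij}\mathsf W .
\]
Suppose that $\sum_{i,j}\ip{z_i}{\Theta_{ij}(\mathsf W)z_j}\ge\lambda\sum_i\ip{z_i}{\mathsf Wz_i}$ on $\Omega$ for all vectors $z_i$, where $\lambda>0$. Then every vector-valued $C^1$ function $F$ with $\int\ip F{\mathsf WF}<\infty$ satisfies
\begin{equation}\label{eq:BL}
 \int_\Omega\ip{F-\bar F}{\mathsf W(F-\bar F)}\le\frac1\lambda\sum_i\int_\Omega\ip{\partial_iF}{\mathsf W\partial_iF},
 \qquad \bar F=\Bigl(\int_\Omega\mathsf W\Bigr)^{-1}\int_\Omega\mathsf WF .
\end{equation}

\subsection{The weighted energy}

A \emph{rate vector} is a probability vector $w\in\R^N$ with positive entries. Define
\[
 \En_w(\K)=\inf\Bigl\{\sum_iw_i\int(\partial_if)^2:\ f\in C_c^1(\K),\ \int f^2=1\Bigr\}.
\]
This quantity decreases as $\K$ grows, and $\En_w(t\K)=t^{-2}\En_w(\K)$.

\begin{lemma}[From energy to signs]\label{lem:signs}
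If a body satisfies $\En_w(\K)\le E$ for every rate vector $w$, where $E>0$, then $9\sqrt E\,\K$ contains a point of $\{-1,1\}^N$.
\end{lemma}
\begin{proof}
Put $\K'=9\sqrt E\,\K$. Any probability vector $w$ is at most twice the rate vector $(w+\one/N)/2$. Hence $\En_w(\K')\le2/81<1/36$, even when $w$ has zero entries.

Consider the convex hull of the vectors $(\int(\partial_if)^2)_{i\le N}$, over normalized $f\in C_c^1(\K')$. It must meet $(-\infty,1/36)^N$, since otherwise a separating functional would be a probability vector with $\En_w(\K')\ge1/36$. So there are finitely many normalized $f_j$ and convex coefficients $t_j$ for which
\[
 J=4\sum_jt_j\int\nabla f_j\nabla f_j^\top
\]
has all diagonal entries below $1/9$. Compact support makes $J$ positive definite. By Cauchy--Schwarz, the density $\rho=\sum_jt_jf_j^2$ satisfies $\int|\partial_u\rho|\le|J^{1/2}u|$. Intersect $\K'$ with a centered ball containing the support of $\rho$, and change variables by $J^{1/2}$. The directional variation criterion, applied to the vectors $J^{1/2}e_i$, gives the signs.
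\end{proof}

The next lemma uses Lieb's averaging argument \cite{Lieb}.

\begin{lemma}[Two constraints]\label{lem:intersection}
Any two bodies satisfy $\En_w(2(\K_1\cap\K_2))\le\En_w(\K_1)+\En_w(\K_2)$.
\end{lemma}
\begin{proof}
Take normalized test functions $f_1,f_2$ on the two bodies and put $h_z(x)=f_1(x)f_2(x-z)$. Integrating over $x$ and $z$ gives
\[
 \iint h_z^2=1,\qquad \iint(\partial_ih_z)^2=\int(\partial_if_1)^2+\int(\partial_if_2)^2,
\]
because the cross term contains the factor $\int f_1\partial_if_1=0$. Thus some nonzero $h_z$ has Rayleigh quotient at most the sum of the two energies. Translate a point of its support to the origin. The new support lies in $(\K_1-\K_1)\cap(\K_2-\K_2)=2(\K_1\cap\K_2)$.
\end{proof}

\begin{lemma}[From survival to energy]\label{lem:survival}
Let $x(t)$ be the stationary Ornstein--Uhlenbeck process with independent coordinates and $\E x_i(s)x_i(t)=e^{-w_i|t-s|}$. Suppose there are constants $\lambda,b$ such that
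\[
 \Prob\{x(t)\in\K\text{ for all }0\le t\le T\}\ge e^{-\lambda T-b}\qquad(T>0).
\]
Then $\En_w(\K)\le\lambda+1/2$.
\end{lemma}
\begin{proof}
The process killed on leaving $\K$ has a symmetric semigroup $P_T$ on $L^2(\K,\gamma)$. Its form is the closure of $\sum_iw_i\int(\partial_i\phi)^2\dd\gamma$ on $C_c^1(\K)$ \cite[Section~4.4]{FOT}. If $\lambda_0$ is the bottom of the spectrum of this form, the survival probability is $\ip1{P_T1}\le e^{-\lambda_0T}$. Hence $\lambda_0\le\lambda$. Let $f$ be $\phi$ times the square root of the Gaussian density. Integration by parts gives
\[
 \int(\partial_if)^2=\int(\partial_i\phi)^2\dd\gamma+\int\Bigl(\frac12-\frac{x_i^2}4\Bigr)\phi^2\dd\gamma .
\]
Drop the negative term and sum with the weights $w_i$.
\end{proof}

\section{The truncated barrier}\label{sec:barrier}

In this section, $Y_1,\dots,Y_N$ are real matrices of a common shape, and their dilations satisfy
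\begin{equation}\label{eq:dilation}
 B_i=\begin{pmatrix}0&Y_i^\top\\Y_i&0\end{pmatrix}\in\R^{m\times m},\qquad
 \sum_iB_i^2\preceq\nu I,\qquad \nu\le\frac1{256}.
\end{equation}
Write $X=B(x)$ and $\Omega=\{x:\norm X<1\}$. The eigenvalues $\lambda_a$ of $X$ are symmetric about zero. On $\Omega$, put
\[
 g(t)=\frac1{1-t},\qquad G=g(X)\succeq\tfrac12I,\qquad P=\one_{\{X>1/2\}}.
\]
For a smooth function $f$, let $f[s,t]=(f(s)-f(t))/(s-t)$, with $f[t,t]=f'(t)$. We use the standard formulas, in an eigenbasis of $X$,
\begin{equation}\label{eq:derivatives}
 (\partial_if(X))_{ab}=f[\lambda_a,\lambda_b](B_i)_{ab},\qquad
 \ip y{\nabla^2(\Tr f(X))\,y}=\sum_{a,b}f'[\lambda_a,\lambda_b]B(y)_{ab}^2 .
\end{equation}

\subsection{The measure}

Fix a smooth $\psi$ with values in $[0,1]$, equal to $0$ for $t\le1/2$ and to $1$ for $t\ge3/4$. Define $v$ on $(-1,1)$ by $v''=\psi g^2$ and $v=0$ for $t\le1/2$. Then
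\begin{equation}\label{eq:kernel}
 0\le v'(t)\le g(t)\one_{\{t>1/2\}},\qquad
 \tfrac12g(s)g(t)\one_{\{\max(s,t)\ge7/8\}}\le v'[s,t]\le g(s)g(t)\one_{\{\max(s,t)>1/2\}} .
\end{equation}
The upper bounds follow from $g'=g^2$ and $g[s,t]=g(s)g(t)$. For the lower bound, let $s<t$ and $t\ge7/8$. Since $g(t)\ge8$,
\[
 v'(t)-v'(s)\ge g(t)-\max\{g(s),4\}\ge\tfrac12(g(t)-g(s)).
\]

Given $0<\delta\le1$, put $\beta=2100/\delta$ and
\begin{equation}\label{eq:potential}
 V(x)=\frac\delta2\Tr X^2+\beta\Tr v(X),\qquad U(x)=\frac12|x|^2+V(x),
\end{equation}
with both equal to $+\infty$ outside $\Omega$. The \emph{barrier measure} is the probability measure $\mu$ with density proportional to $e^{-U}$, and $\E$ denotes its expectation. The function $V$ is even and convex. Thus $\E X=0$, and \eqref{eq:domination} applied to $|Xu|^2$ gives
\begin{equation}\label{eq:secondmoment}
 \E X^2\preceq\nu I .
\end{equation}
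Near the boundary, $e^{-V}=O((1-\norm X)^\beta)$, while the first two derivatives of $V$ are $O((1-\norm X)^{-2})$. These constants may depend on the data. As $\beta\ge2100$, the function $e^{-V}$ is $C^2$ on $\R^N$ with bounded derivatives, and all resolvent moments used below are finite.

\subsection{Curvature with a resolvent weight}

Let $W$ be either $G$ or $G\otimes G$. For a vector-valued function, write $\norm F_W^2=\E\ip F{WF}$ and $\bar F=(\E W)^{-1}\E WF$.

\begin{lemma}[Weighted variance]\label{lem:curvature}
Every $C^1$ function with $\norm F_W<\infty$ satisfies
\begin{equation}\label{eq:variance}
 \norm F_W^2-\ip{\E WF}{(\E W)^{-1}\E WF}=\norm{F-\bar F}_W^2\le2\sum_i\norm{\partial_iF}_W^2 .
\end{equation}
\end{lemma}
\begin{proof}
Fix $x\in\Omega$ and put $E_i=G^{1/2}B_iG^{1/2}$. We first show that all $\zeta_1,\dots,\zeta_N\in\R^m$ satisfy
\begin{equation}\label{eq:swap}
 \sum_{i,j}\ip{E_j\zeta_i}{E_i\zeta_j}\le\frac14\sum_{i,j}(\partial_{ij}U)\ip{\zeta_i}{\zeta_j}.
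\end{equation}
For two families $E,E'$ of symmetric matrices, define
\[
 q(E,E')=\sum_{i,j}\ip{E_j\zeta_i}{E'_i\zeta_j},\qquad T(E)_{abc}=\sum_j(E_j)_{ab}(\zeta_j)_c .
\]
Expanding gives $q(E,E')=\sum_{a,b,c}T(E)_{abc}T(E')_{acb}$. Two applications of Cauchy--Schwarz therefore yield
\[
 |q(E,E')|\le|T(E)|\,|T(E')|,\qquad
 q(E,E)\le\sum_{i,j}|E_j\zeta_i|^2\le\Bigl\|\sum_jE_j^2\Bigr\|\sum_i|\zeta_i|^2 .
\]
Also $|T(E)|^2=\sum_c\norm{E(y^c)}_\F^2$, where $y^c=((\zeta_j)_c)_{j\le N}$.

Let $Q=\one_{\{X<7/8\}}$, and split $E_i$ into $E_i^0=QE_iQ$ and $E_i^1=E_i-E_i^0$. We have $GQ\preceq8I$. Together with \eqref{eq:derivatives} and \eqref{eq:kernel}, this gives
\[
 \sum_i(E_i^0)^2\preceq64\nu I,\qquad
 \norm{E^0(y)}_\F^2\le64\norm{B(y)}_\F^2,\qquad
 \norm{E^1(y)}_\F^2\le2\ip y{\nabla^2(\Tr v(X))\,y}.
\]
Use the variance estimate for $q(E^0,E^0)$ and the tensor estimate for the other three terms:
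\begin{align*}
 q(E,E)&\le64\nu\sum_i|\zeta_i|^2+\frac\delta{256}|T(E^0)|^2+\Bigl(1+\frac{256}\delta\Bigr)|T(E^1)|^2\\
 &\le\sum_c\Bigl(\frac14|y^c|^2+\frac\delta4\norm{B(y^c)}_\F^2+\frac{514}\delta\ip{y^c}{\nabla^2(\Tr v(X))\,y^c}\Bigr)
 \le\frac14\sum_c\ip{y^c}{\nabla^2U\,y^c}.
\end{align*}
This is \eqref{eq:swap}.

Since $\partial_iG=GB_iG$, direct differentiation gives
\begin{gather*}
 \Theta_{ij}(G)=-GB_jGB_iG,\qquad
 \Theta_{ij}(G\otimes G)=\Theta_{ij}(G)\otimes G+G\otimes\Theta_{ij}(G),\\
 \Theta_{ij}(e^{-U}W)=e^{-U}\bigl((\partial_{ij}U)W+\Theta_{ij}(W)\bigr).
\end{gather*}
Put $\zeta_i=W^{1/2}z_i$. When $W=G$, the sum $-\sum_{i,j}\ip{z_i}{\Theta_{ij}(W)z_j}$ is the left side of \eqref{eq:swap}. When $W=G\otimes G$, it is a sum of two such expressions, with $E_i$ acting on one tensor factor. The bound \eqref{eq:swap} applies to each after expanding in an orthonormal basis of the other factor. In both cases, using $\nabla^2U\succeq I$,
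\[
 \sum_{i,j}\ip{z_i}{\Theta_{ij}(e^{-U}W)z_j}\ge\frac12e^{-U}\sum_{i,j}(\partial_{ij}U)\ip{\zeta_i}{\zeta_j}\ge\frac12e^{-U}\sum_i\ip{z_i}{Wz_i}.
\]
Now apply \eqref{eq:BL} with $\lambda=1/2$.
\end{proof}

\begin{proposition}[Poincar\'e inequality with the ordinary mean]\label{prop:poincare}
For both choices of $W$ we have $\E W\preceq2I$. Moreover, every $C^1$ function with $\norm F_W<\infty$ satisfies
\begin{equation}\label{eq:poincare}
 \norm F_W^2\le4|\E F|^2+60\sum_i\norm{\partial_iF}_W^2 .
\end{equation}
\end{proposition}
\begin{proof}
The first assertion uses the test function of \cite{AS1}. Let $u$ be a unit top eigenvector of $\E W$, with eigenvalue $s$, and put $H=I-X$.

For $W=G$, take $F=Hu$ in \eqref{eq:variance}. This gives $1-1/s\le2\nu s$, which excludes $s=2$. The same holds with $tB_i$ in place of $B_i$, for every $t\in[0,1]$. The resulting $s(t)$ is continuous by dominated convergence, because $Ge^{-V}$ extends by zero to a bounded continuous function of $X$. As $s(0)=1$, we conclude that $\E G\preceq2I$.

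For $W=G\otimes G$, take $F=(H\otimes H)u$. By \eqref{eq:secondmoment} and Cauchy--Schwarz,
\[
 \norm F_W^2=1+\E\ip u{(X\otimes X)u}\ge1-\nu .
\]
We have $\partial_iF=-(B_i\otimes H+H\otimes B_i)u$. Since $H\preceq2I$ and $\E G\preceq2I$,
\[
 \sum_i\norm{(B_i\otimes H)u}_W^2=\sum_i\E\ip u{(B_iGB_i\otimes H)u}\le4\nu,
\]
and likewise for the other term. Thus \eqref{eq:variance} gives $1-\nu-1/s\le32\nu$, and $s<2$.

Finally, $W\succeq I/4$ implies $|\bar F-\E F|\le2\norm{F-\bar F}_W$. Hence
\[
 \norm F_W\le\norm{F-\bar F}_W+\sqrt2\,|\bar F|\le(1+2\sqrt2)\norm{F-\bar F}_W+\sqrt2\,|\E F| .
\]
Square this and use \eqref{eq:variance}.
\end{proof}

\section{A small-ball inequality with Gaussian decay}\label{sec:smallball}

We first show that the singularity of the resolvent costs no more than the number of moderately large eigenvalues.

\begin{lemma}[Resolvent mass near the boundary]\label{lem:boundary}
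If $\nu\le1/3000$, the barrier measure satisfies $\E\Tr(PG)\le12m\,e^{-1/(32\nu)}$.
\end{lemma}
\begin{proof}
Put $b=\E\Tr(PG)$ and $n=\E\#\{a:\lambda_a>1/4\}$. Choose a smooth $\phi$ with values in $[0,1]$ and $|\phi'|\le5$, equal to $0$ for $t\le1/4$ and to $1$ for $t\ge1/2$. Apply \eqref{eq:poincare} with $W=G$ to each column of $\phi(X)$ and add. Since $\norm{\E\phi(X)}_\F^2\le n$, formula \eqref{eq:derivatives} gives
\[
 b\le\E\Tr(\phi(X)^2G)\le4n+60\,\E\sum_{a,a'}g(\lambda_a)\phi[\lambda_a,\lambda_{a'}]^2s_{aa'},
 \qquad s_{aa'}=\sum_i(B_i)_{aa'}^2 .
\]
The symmetric array $s_{aa'}$ has row sums at most $\nu$. The divided difference vanishes unless one argument exceeds $1/4$, and $g\le2$ on $(-1,1/2]$. Therefore
\[
 g(s)\phi[s,t]^2\le25\bigl(g(s)\one_{\{s>1/2\}}+2\cdot\one_{\{s>1/4\}}+2\cdot\one_{\{t>1/4\}}\bigr).
\]
It follows that $b\le4n+1500\nu(b+4n)$, so $b\le12n$.

The function $\Tr e^{\theta X}$ is even and convex in $x$. For $\theta>0$, inequalities \eqref{eq:domination} and \eqref{eq:mgf} give $n\le me^{\theta^2\nu/2-\theta/4}$. Take $\theta=1/(4\nu)$.
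\end{proof}

\begin{theorem}[Gaussian small balls]\label{thm:smallball}
If $A_i$ are real symmetric $d\times d$ matrices with $\sum_iA_i^2\preceq I$, then
\[
 \gamma\{x:\norm{A(x)}<R\}\ge\exp\bigl(-d\,e^{-R^2/128}\bigr)\qquad(R\ge55).
\]
\end{theorem}
\begin{proof}
Use $Y_i=A_i/R$ in \eqref{eq:dilation}, so that $m=2d$ and $\nu=R^{-2}\le1/3000$. Choose $\delta=e^{-R^2/64}$ and put $Z(t)=\E_\gamma e^{-V(tx)}$ for $0\le t\le1$. Then $Z(0)=1$, and $Z(1)$ is a lower bound for the measure in question.

Let $\E_t$ refer to the barrier measure of the family $tB_i$, and write $X_t=tB(x)$. Differentiate under the integral, and use \eqref{eq:kernel}, \eqref{eq:secondmoment}, and Lemma~\ref{lem:boundary}:
\begin{align*}
 -t\,(\log Z)'(t)&=\E_t\bigl[\delta\Tr X_t^2+\beta\Tr X_tv'(X_t)\bigr]\\
 &\le\delta t^2\nu m+12\beta m\,e^{-R^2/(32t^2)}\le t^2m\,(\delta+12\beta\delta^2).
\end{align*}
The last step uses $e^{-a/t^2}\le t^2e^{-a}$ for $a\ge1$. Integration gives $-\log Z(1)\le25201\,d\,e^{-R^2/64}$. This is at most $d\,e^{-R^2/128}$ for $R\ge55$.
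\end{proof}

Diagonal matrices with independent entries show that the dependence on $d$ and $R$ is correct, apart from the constant $128$.

\section{Matrices with one small variance}\label{sec:tall}

When the row variance of a rectangular series is small, its square is close to a fixed matrix in mean square. This gives a bound on the resolvent near the boundary in every direction, rather than only in trace.

\begin{proposition}[Energy of a tall family]\label{prop:tall}
Let $0<\eta\le1$, and let real matrices $Y_i$ satisfy
\[
 \sum_iY_i^\top Y_i\preceq I,\qquad \sum_iY_iY_i^\top\preceq\eta^2I,\qquad \norm{Y_i}_\F\le\kappa .
\]
Then every rate vector has $\En_w(\{x:\norm{Y(x)}<16\})\le\frac14+206\,\eta\kappa^2$.
\end{proposition}
\begin{proof}
Let $B_i$ be the dilations of $Y_i/16$. Take $\nu=1/256$, $\delta=\eta$, and $W=G\otimes G$. The body in the statement is $\Omega$. Since $\sum_iB_i^2\preceq\nu\diag(I,\eta^2I)$ and each $B_j$ exchanges the two blocks,
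\begin{equation}\label{eq:twostep}
 \sum_{i,j}B_jB_i^2B_j\preceq\nu^2\eta^2I .
\end{equation}

Put $M=\E X^2$. For a unit vector $u\in\R^m\otimes\R^m$, let $F=((X^2-M)\otimes I)u$. Both $F$ and its first derivatives have mean zero, and $\partial_{ij}F=((B_iB_j+B_jB_i)\otimes I)u$ is constant. Apply \eqref{eq:poincare} twice, then $\E W\preceq2I$ and \eqref{eq:twostep}:
\[
 \norm F_W^2\le60^2\cdot2\sum_{i,j}|\partial_{ij}F|^2\le28800\,\nu^2\eta^2\le\eta^2 .
\]
Let $W'=PG\otimes G\preceq W$, define the seminorm $\norm\cdot_{W'}$ as before, and put $q=\norm{\E W'}^{1/2}$. We have $X^4P\succeq P/16$, and $(M\otimes I)u$ is a fixed vector of length at most $\nu$. Hence
\[
 \norm u_{W'}\le4\norm{(X^2\otimes I)u}_{W'}\le4\norm F_W+4\norm{(M\otimes I)u}_{W'}\le4\eta+4\nu q .
\]
Maximizing over $u$ gives $q\le5\eta$.

Regard $B_i$ as a vector in $\R^m\otimes\R^m$. By \eqref{eq:derivatives} and \eqref{eq:kernel}, $\partial_{ii}\Tr v(X)\le2\ip{B_i}{W'B_i}$. Since $\norm{B_i}_\F^2\le\kappa^2/128$,
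\[
 \E\,\partial_{ii}U\le1+(\delta+50\beta\eta^2)\norm{B_i}_\F^2\le1+821\,\eta\kappa^2 .
\]
Let $f$ be the square root of the density of $\mu$. Integration by parts gives
\[
 \int(\partial_if)^2=\tfrac14\E(\partial_iU)^2=\tfrac14\E\,\partial_{ii}U .
\]
To obtain compact support, multiply $f$ by $h(U/t)$, where $h$ is smooth, compactly supported, and equal to one near zero. The sublevel sets of $U$ are compact in $\Omega$. By dominated convergence, the norms and energies converge to those of $f$ as $t\to\infty$.
\end{proof}

\section{Existence by separating scales}\label{sec:existence}

Until the last subsection, the $A_i$ are real symmetric $D\times D$ matrices with $\sum_iA_i^2\preceq I$ and $\norm{A_i}_\F\le\kappa$, where $\kappa\ge1$. Fix a rate vector $w$ and put
\begin{equation}\label{eq:parameters}
 L=16\kappa^4,\qquad R^2=3025+1280\log\kappa .
\end{equation}
The decomposition below depends on $w$, but $R$ does not.

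\subsection{The scale matrix}

The map $\Phi(M)=\sum_iA_iMA_i$ preserves positive semidefinite matrices and does not increase their trace. Define
\[
 S_0=\sum_iw_iA_i^2+\frac ID,\qquad S=\sum_{j\ge0}2^{-j}\Phi^j(S_0).
\]
Then $S$ is positive definite and
\begin{equation}\label{eq:scale}
 \sum_iw_iA_i^2\preceq S,\qquad \Tr S\le4\kappa^2,\qquad \Phi(S)=2(S-S_0)\preceq2S .
\end{equation}
For $k\in\mathbb Z$, let $Q_k$ be the spectral projection of $S$ for $(L^{-k-1},L^{-k}]$, and put $\Pi_k=Q_k+Q_{k+1}$. Only finitely many of these are nonzero. Split each input into block diagonals:
\[
 A_i^{(j)}=\sum_kQ_{k+j}A_iQ_k,\qquad Y_i=\sum_{j\ge2}A_i^{(j)},\qquad
 A_i=A_i^{(-1)}+A_i^{(0)}+A_i^{(1)}+Y_i+Y_i^\top .
\]
The norm of a block diagonal is the largest norm of its blocks. Consequently
\begin{equation}\label{eq:split}
 \norm{A(x)}\le3\max_k\norm{\Pi_kA(x)\Pi_k}+2\norm{Y(x)} .
\end{equation}

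\subsection{Distant scales}

\begin{lemma}\label{lem:far}
The body $\K_{\rm far}=\{x:\norm{Y(x)}<80\}$ has $\En_w(\K_{\rm far})\le206+\frac14$.
\end{lemma}
\begin{proof}
For a family $M=(M_i)$, the expression $\norm M_{\rm col}=\norm{\sum_iM_i^\top M_i}^{1/2}$ is a norm. We have
\[
 \norm{A^{(j)}}_{\rm col}^2=\max_k\norm{Q_k\Phi(Q_{k+j})Q_k}\le1 .
\]
For $j\ge2$, combine $Q_{k-j}\preceq L^{k-j+1}S$ with \eqref{eq:scale} to get
\[
 Q_k\Phi(Q_{k-j})Q_k\preceq2L^{k-j+1}Q_kSQ_k\preceq2L^{1-j}Q_k .
\]
Since $Y_i^\top=\sum_{j\ge2}A_i^{(-j)}$, it follows that
\[
 \norm{Y^\top}_{\rm col}\le\sum_{j\ge2}\sqrt{2L^{1-j}}=\frac{\sqrt2}{\sqrt L-1}\le\kappa^{-2}.
\]
Subtracting the other four terms from $A$ now gives $\norm Y_{\rm col}\le1+3+1=5$. Also $\norm{Y_i}_\F\le\kappa$. Apply Proposition~\ref{prop:tall} to $Y_i/5$ with $\eta=\kappa^{-2}$.
\end{proof}

\subsection{Neighboring scales}

\begin{lemma}\label{lem:near}
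The body $\K_{\rm near}=\{x:\norm{\Pi_kA(x)\Pi_k}<7R\text{ for all }k\}$ has $\En_w(\K_{\rm near})\le\frac32$.
\end{lemma}
\begin{proof}
Consider the indices $k$ with $d_k=\rank\Pi_k>0$. On the range of $\Pi_k$ we have $L^{-k-2}I\preceq S\preceq L^{-k}I$. Hence, by \eqref{eq:scale},
\begin{equation}\label{eq:blocks}
 \sum_i(\Pi_kA_i\Pi_k)^2\preceq I,\qquad
 \sum_iw_i(\Pi_kA_i\Pi_k)^2\preceq L^{-k}I,\qquad
 \sum_kL^{-k}d_k\le2L^2\Tr S\le2048\,\kappa^{10}.
\end{equation}
Let $x(t)$ be the process of Lemma~\ref{lem:survival}. Put $X_k(t)=\Pi_kA(x(t))\Pi_k$ and $\tau_k=L^k/2$. The increments of $x_i$ over time $h$ have variance at most $2w_ih$. So an increment of $X_k$ over time $2^{-j}\tau_k$ is a Gaussian series in dimension $d_k$ with matrix variance at most $2^{-j}$.

On an interval $[t_0,t_0+\tau_k]$, impose the following conditions:
\begin{itemize}
\item $\norm{X_k(t_0)}<R$;
\item for every $j\ge1$, each of the $2^j$ dyadic increments of length $2^{-j}\tau_k$ has norm less than $2^{-j/4}R$.
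\end{itemize}
Expand $t-t_0$ in binary and use continuity of the path. The conditions imply
\[
 \norm{X_k(t)}\le R\sum_{j\ge0}2^{-j/4}<7R
\]
throughout the interval. By Theorem~\ref{thm:smallball}, the negative logarithms of their probabilities sum to at most
\[
 d_k\sum_{j\ge0}2^j\exp(-2^{j/2}R^2/128)\le2d_ke^{-R^2/128}.
\]
Here we used $2^{j/2}\ge1+j/3$ and $R^2/128\ge23$.

For each $k$, cover $[0,T]$ by at most $T/\tau_k+1$ such intervals. Every condition is a symmetric convex event for the Gaussian process $x$. Gaussian correlation, applied over all blocks and intervals, gives the hypothesis of Lemma~\ref{lem:survival} with $b=2\sum_kd_k$ and
\[
 \lambda=4e^{-R^2/128}\sum_kL^{-k}d_k\le8192\,\kappa^{10}e^{-R^2/128}\le1 .
\]
The last two inequalities are \eqref{eq:blocks} and \eqref{eq:parameters}.
\end{proof}

\subsection{Proof of the upper bounds}

By \eqref{eq:split}, every point of $2(\K_{\rm near}\cap\K_{\rm far})$ has $\norm{A(x)}<42R+320\le48R$. Lemmas~\ref{lem:intersection}, \ref{lem:far}, and~\ref{lem:near} give
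\[
 \En_w(\{x:\norm{A(x)}<48R\})\le208 .
\]
This body does not depend on $w$. Lemma~\ref{lem:signs} therefore provides signs with $\norm{A(\chi)}\le6240R$.

For the Hermitian inputs of Theorem~\ref{thm:general}, scale so that $\sigma=1$. Then pass to the real matrices of the maps $A_i$ on $\mathbb C^D=\R^{2D}$. This preserves the variance and the norms of signed sums, and doubles squared Frobenius norms. Apply the preceding argument with $\max\{1,2\kappa^2\}$ in place of $\kappa^2$. Then $R\le76\sqrt{\log(2+\kappa^2)}$, and $6240\cdot76<10^6$. This proves the upper bound in Theorem~\ref{thm:general}, and with it the upper bound in Theorem~\ref{thm:main}.\qed

\section{Matching lower bounds}\label{sec:lower}

The examples adapt classical ones; see \cite[Section~4.1]{Mat} for the diagonal case and \cite{AS2} for stars and sharper rank-one constants. We give details because the hypotheses must hold for every choice of parameters.

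\paragraph{Theorem~\ref{thm:general}.}
Take $\sigma=1$. If $\kappa^2<2$, choose $N\ge2/\kappa^2$ and $A_i=N^{-1/2}(e_0e_i^\top+e_ie_0^\top)$. The hypotheses hold and every signing has norm one. If $\kappa^2\ge2$, put $N=\lfloor\log_2\kappa^2\rfloor$ and $A_i=N^{-1/2}\diag(s_i)_{s\in\{-1,1\}^N}$. Then $\sum_iA_i^2=I$ and $\norm{A_i}_\F^2\le2^N\le\kappa^2$. The diagonal entry $s=\chi$ shows that every signing has norm $\sqrt N$.

\paragraph{Theorem~\ref{thm:main} when $r\varepsilon\le60$.}
Let $n=\lceil2/\varepsilon\rceil$. The rank-one matrices $n^{-1}(e_a-e_b)(e_a-e_b)^\top$, for $1\le a<b\le n$, have norm $2/n\le\varepsilon$ and sum to the identity on $\one^\perp$. A signed sum has off-diagonal entries $\pm1/n$ and rank at most $n-1$. Comparing with its Frobenius norm, its squared operator norm is at least $1/n\ge\varepsilon/3$.

\paragraph{Theorem~\ref{thm:main} when $r\varepsilon>60$.}
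Put
\[
 k=\min\{\lfloor\log_{12}(r\varepsilon/5)\rfloor,\lceil2/\varepsilon\rceil\}\ge1,\qquad
 \ell=\lceil2/(k\varepsilon)\rceil,\qquad N=k\ell,
\]
so that $2/\varepsilon\le N\le5/\varepsilon$. By Paley--Zygmund and symmetry, a sum of $\ell$ random signs is at least $\sqrt\ell/2$ with probability at least $3/32>1/11$. Splitting the coordinates into $k$ blocks, we see that a uniform $s\in\{-1,1\}^N$ has $\ip s\chi\ge\sqrt{kN}/2$ with probability at least $11^{-k}$, for each fixed $\chi$. Draw $m=11^kN$ independent vectors $s^j$. Since $2^Ne^{-N}<1$, there is an outcome in which every $\chi$ satisfies this inequality for some $j$.

Let $T_j$ be a largest sign class of $s^j$, let $T_0=[N]$, and define
\[
 A_i=\diag\bigl(\one_{\{i\in T_j\}}/|T_j|\bigr)_{0\le j\le m}.
\]
These matrices sum to $I$, have norm at most $2/N\le\varepsilon$, and have rank at most $m+1\le12^kN\le r$. For every signing and every $j\ge1$,
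\[
 |\ip{s^j}\chi|=\Bigl|2\sum_{i\in T_j}\chi_i-\sum_{i\in T_0}\chi_i\Bigr|\le3N\norm{A(\chi)} .
\]
Hence $\norm{A(\chi)}\ge\frac16\sqrt{k/N}\ge\frac16\sqrt{k\varepsilon/5}$. By the choice of $k$, this is at least an absolute constant times $\min\{1,\sqrt{\varepsilon\log(2+r\varepsilon)}\}$.\qed

\section{Partitions and simultaneously thin trees}\label{sec:applications}

Put $C_1=4\cdot10^6$. Repeated halving turns the signing theorem into a partition theorem.

\begin{corollary}[Many parts]\label{cor:partition}
Let $A_i\succeq0$ satisfy $\sum_iA_i=I$, $\norm{A_i}\le\varepsilon$, and $\norm{A_i}_\F\le\kappa$. Let $k$ be a power of two such that
\[
 \Delta=C_1\sqrt{k\varepsilon\log(2+k\kappa^2/\varepsilon)}\le1 .
\]
Then the indices can be partitioned into $k$ sets $T$, each with $\norm{k\sum_{i\in T}A_i-I}\le\Delta$.
\end{corollary}
\begin{proof}
Write $\ell=\log(2+k\kappa^2/\varepsilon)$. Suppose that after $t<\log_2k$ rounds, a part has sum $B$ with $\norm{2^tB-I}\le1$. Theorem~\ref{thm:general} applies to it with $\sigma^2=2^{1-t}\varepsilon$. The two sign classes have sums $B_\pm$ with
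\[
 \norm{2^{t+1}B_\pm-2^tB}\le10^6\sqrt{2^{t+1}\varepsilon\ell}.
\]
These errors add up to at most $\Delta\le1$, which continues the induction and proves the bound.
\end{proof}

Let a connected graph with at least two vertices carry $s$ positive edge weightings. Denote their Laplacians by $L_j$, and let $\rho_e^{(j)}$ be the leverage score of edge $e$ in weighting $j$. Kathuria finds one spanning tree that is $O(\varepsilon\log(2s))$-spectrally thin for all of them when every leverage is at most $\varepsilon$ \cite{K3}. His direct-sum reduction now allows $s$ to be replaced by an effective number of weightings per edge.

\begin{corollary}[Thin trees]\label{cor:trees}
Suppose $\rho_e^{(j)}\le\varepsilon$ and $\sum_j(\rho_e^{(j)})^2\le s_*\varepsilon^2$ for all $e$ and $j$. Then there is a spanning tree whose Laplacian in each weighting $j$ is at most $12C_1^2\,\varepsilon\log(2+s_*)\,L_j$.
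\end{corollary}
\begin{proof}
Let $L_{e,j}$ be the Laplacian of the single edge $e$ in weighting $j$. Working on $\one^\perp$ in each summand, put $A_e=\bigoplus_jL_j^{-1/2}L_{e,j}L_j^{-1/2}$. These matrices sum to $I$, with $\norm{A_e}\le\varepsilon$ and $\norm{A_e}_\F^2\le s_*\varepsilon^2$.

Let $k$ be the largest power of two with $C_1^2k\varepsilon\log(2+s_*)\le1/4$. If even $k=1$ fails, any spanning tree satisfies the claim. Otherwise $k\varepsilon\le1$, so Corollary~\ref{cor:partition} applies with $\Delta\le1/2$. In weighting $j$, each part has Laplacian between $L_j/(2k)$ and $3L_j/(2k)$. It is therefore connected, and any of its spanning trees obeys the same upper bound. Finally, maximality of $k$ gives $1/k<8C_1^2\varepsilon\log(2+s_*)$.
\end{proof}

One can always take $s_*=s$. When $s_*$ is bounded, the tree is $O(\varepsilon)$-thin however many weightings there are.

\end{document}
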